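\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}

\title{Lagrangian tori in K3 surfaces and the Thomas-Yau conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\del}{\partial}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Area}{{\rm Area}}
\renewcommand{\Re}{{\rm Re}\,}
\renewcommand{\Im}{{\rm Im}\,}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\begin{abstract}
We study Lagrangian tori in $K3$ surfaces with Ricci-flat K\"ahler metrics. We prove that if $X$ has a special Lagrangian fibration with nodal singular fibers, then $X$ contains embedded Lagrangian tori of arbitrarily small Lagrangian angle which satisfy the hypotheses of Thomas-Yau, but are not Hamiltonian isotopic to any special Lagrangian. Their mean curvature flow becomes singular in finite time. This disproves the conjectures of Thomas and Thomas-Yau, in their original formulation by Hamiltonian isotopy classes, even for almost calibrated Lagrangians. The main analytic ingredient is an approximate conservation law for the Gauss map. As a second application, we prove that special Lagrangian tangent flows of almost calibrated surfaces are unique, whatever their multiplicities.
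\end{abstract}

\maketitle

\section{Introduction}

Under mirror symmetry, special Lagrangian submanifolds are expected to correspond to Hermitian-Yang-Mills connections. The latter exist precisely on polystable bundles. This led Thomas \cite{T} and Thomas-Yau \cite{TY} to propose that a stability condition decides whether a Lagrangian can be deformed to a special Lagrangian, and that the mean curvature flow carries out the deformation.

Let $(X,\omega,\Omega)$ be a compact Calabi-Yau manifold with its Ricci-flat metric. An oriented Lagrangian $L$ is {\em graded} if $\Omega|_L=e^{i\theta}dVol$ for a real function $\theta$, and {\em almost calibrated} if $|\theta|<\pi/2$. Write $Z(L)=\int_L\Omega$, and let $\phi(L)$ be the argument of $Z(L)$, lifted to $\mathbb{R}$ using the grading. By a {\em decomposition} of $L$ we mean a Hamiltonian isotopy from $L$ to a graded connected sum $L_1\#L_2$, formed at points or along a clean intersection, of closed, connected, embedded, graded Lagrangians with $Z(L_k)\neq0$. All we shall use about this operation is that $[L]=[L_1]+[L_2]$. Thomas calls $L$ {\em stable} if no decomposition has $\phi(L_1)\geq\phi(L_2)$.

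\begin{conj}\label{conj}
Let $L\subset X$ be a closed, embedded, almost calibrated Lagrangian.
\begin{itemize}
\item[(A)] {\rm (Thomas, \cite[Conjecture 5.2]{T})} If $L$ is stable, then it is Hamiltonian isotopic to a special Lagrangian.
\item[(B)] {\rm (Thomas-Yau, \cite[Conjecture 7.3]{TY})} Suppose that one of the conditions
\begin{equation}\label{eq: TY}
\{\phi(L_1),\phi(L_2)\}\not\subset(\inf_L\theta,\sup_L\theta),\qquad {\rm Vol}(L)\leq|Z(L_1)|+|Z(L_2)|
\end{equation}
holds for all decompositions of $L$. Then the mean curvature flow of $L$ exists for all time and converges to a special Lagrangian in the Hamiltonian isotopy class of $L$.
\end{itemize}
\end{conj}

There is a good deal of evidence in special situations. Thomas-Yau \cite{TY} treated a class of symmetric examples, and Lotay-Oliveira \cite{LO1} proved circle invariant versions of both statements in Gibbons-Hawking spaces. H. Li \cite{HLi} proved convergence when the mean curvature is small relative to the geometry of $L$. An effective form of his theorem was used by Collins-Jacob-Lin \cite{CJL} to construct special Lagrangian fibrations on Tian-Yau surfaces.

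In the other direction, Neves \cite{N2} showed that in dimension $2$ every Hamiltonian isotopy class contains a Lagrangian whose flow becomes singular. His examples are not almost calibrated, and they have no bearing on (A). Lotay-Oliveira \cite{LO2} found neck pinches for unstable almost calibrated spheres. Neck pinches were analyzed in general by Lotay-Schulze-Sz\'ekelyhidi \cite{LSS}, and Sz\'ekelyhidi \cite{Sz} showed that nondegenerate ones occur and persist under perturbation. Joyce \cite{J} has argued that singularities should be expected even in the stable case. He proposed a flow with surgeries, with isomorphism in the Fukaya category in place of Hamiltonian isotopy; see also \cite{YLi}.

In this paper we show that both parts of Conjecture~\ref{conj} fail, and that the obstruction lies in the Hamiltonian isotopy class itself.

\begin{thm}\label{thm: main}
Let $(X,\omega,\Omega)$ be a $K3$ surface with a Ricci-flat K\"ahler metric. Suppose that $X$ has a special Lagrangian torus fibration, of phase zero, all of whose singular fibers are of Kodaira type $I_1$. Then for every $\epsilon>0$ there is an embedded Lagrangian torus $L\subset X$, Lagrangian isotopic to a fiber and with $|\theta|<\epsilon$, such that
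\begin{enumerate}
\item both conditions in~\eqref{eq: TY} hold for every decomposition of $L$;
\item no special Lagrangian is Hamiltonian isotopic to $L$;
\item the mean curvature flow of $L$ becomes singular in finite time. So does the flow of every Lagrangian which is Hamiltonian isotopic to $L$ and sufficiently $C^1$ close to it.
\end{enumerate}
\end{thm}

For a very general K\"ahler class these tori have no decompositions at all, and we obtain

\begin{cor}\label{cor: main}
Conjecture~\ref{conj} is false. More precisely:
\begin{enumerate}
\item Part {\rm (B)} fails on a projective $K3$ surface with integral K\"ahler class.
\item Parts {\rm (A)} and {\rm (B)} both fail for a torus $L$ in a $K3$ surface with the following property: $[L]$ is not the sum of the classes of two integral Lagrangian cycles, singular or not, with $\Re Z>0$.
\item In every dimension $n\geq2$ there is an embedded, almost calibrated torus in a compact Calabi-Yau $n$-fold which has this property and whose flow becomes singular in finite time.
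\end{enumerate}
\end{cor}

\begin{rk}
These results do not contradict the reformulations in \cite{J,YLi}. They show that surgery, and a change of Hamiltonian isotopy class, cannot be avoided there. The construction uses $b_1(L)>0$ and says nothing about spheres. The examples with $n\geq3$ are products.
\end{rk}

Our starting point is the idea by which Collins-Jacob-Lin \cite[Section 5]{CJL} identify the limits of their flows. After hyper-K\"ahler rotation, all special Lagrangian tori in a homology class are fibers of one elliptic fibration, and Floer theory prevents two fibers from being Hamiltonian isotopic. They apply this far from the singular fibers, where the flow converges. We apply it next to a nodal fiber, where it shows that a certain torus has no possible limit. The torus is obtained by pushing a fiber across the nodal one. This is a form of the nodal slide of Symington \cite{Sy}, which relates the Clifford and Chekanov tori \cite{Aur,Vi}; Evans \cite{Ev} has observed that transition along an equivariant flow in $\mathbb{P}^2$. We distinguish our torus from the fibers by Chekanov's method of versal deformations \cite{Ch1}.

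Part (3) of Theorem~\ref{thm: main} does not follow formally from part (2), since a smooth flow could leave its Hamiltonian isotopy class by passing through immersions. To exclude this we show that the Gaussian average of the anti-self-dual Gauss map is conserved, up to errors controlled by the monotonicity formula. The estimate does not require the surface to be graphical, and so it has a second consequence.

\begin{thm}\label{thm: unique}
Let $L_t$, $t<t_0$, be a mean curvature flow of closed, almost calibrated Lagrangians in a compact Calabi-Yau surface. If one tangent flow at $(p,t_0)$ is a special Lagrangian cone, with arbitrary multiplicities, then it is the only tangent flow at $(p,t_0)$.
\end{thm}

Uniqueness was proved for two transverse planes by Lotay-Schulze-Sz\'ekelyhidi \cite{LSS}, and for cones of multiplicity one by Li-Sz\'ekelyhidi \cite{LS}. To our knowledge it was not known for any cone of higher multiplicity.

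We end with an outline. Section~\ref{sec: tori} constructs the tori and proves that their Hamiltonian isotopy classes contain no special Lagrangian. Section~\ref{sec: gauss} contains the conservation law. In Section~\ref{sec: flow} we use it to show that the flow stays embedded, and deduce that it becomes singular. In Section~\ref{sec: TY} we check the stability hypotheses and prove Theorem~\ref{thm: main} and Corollary~\ref{cor: main}. Theorem~\ref{thm: unique} is proved in Section~\ref{sec: unique}.

\section{Lagrangian tori near a nodal fiber}\label{sec: tori}

In this section we construct the tori of Theorem~\ref{thm: main}. We first fix conventions. Let $(X,g,J,\omega,\Omega)$ be a compact Calabi-Yau surface, normalized so that $\omega,\Re\Omega,\Im\Omega$ are the K\"ahler forms of parallel complex structures $J$, $I$ and $K=JI$. Put
\[
I_\theta=\cos\theta\,I+\sin\theta\,K,\qquad K_\theta=JI_\theta=\del_\theta I_\theta .
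\]
By Wirtinger's inequality, an oriented plane is Lagrangian with angle $\theta$ if and only if it is an $I_\theta$-complex line with its complex orientation. The mean curvature flow preserves graded Lagrangians, and
\begin{equation}\label{eq: heat}
H=J\nabla\theta,\qquad \del_t\theta=\Delta\theta ;
\end{equation}
see \cite{Sm,TY}. In particular $\sup|\theta|$ does not increase.

The {\em flux} of an isotopy of closed embedded Lagrangians with velocity $Y$ is the class of the closed form $\iota_Y\omega$ on the Lagrangian. If it vanishes at all times, then the isotopy is induced by a Hamiltonian isotopy of $X$. We write $L\sim L'$ for Hamiltonian isotopic Lagrangians. By~\eqref{eq: heat}, a graded flow satisfies $L_t\sim L_0$ for as long as it remains embedded.

\subsection{The model geometry}

Let $X$ be as in Theorem~\ref{thm: main}. The fibration is an elliptic fibration $\pi:(X,I)\rightarrow\mathbb{P}^1$. We denote its fibers by $F_z$, their class by $[F]$, and their area by $Z_0=Z([F])$. A line bundle on a $K3$ surface is determined by its Chern class, and $h^0(\mathcal{O}(F_z))=2$. Hence every effective divisor in the class $[F]$ is a fiber. In particular, an embedded special Lagrangian in this class is a smooth fiber.

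The following is the compact counterpart of the Floer theoretic lemma in \cite[Section 5]{CJL}.

\begin{lem}\label{lem: floer}
If $F_z$ is smooth and $L\sim F_z$, then $L\cap F_z\neq\emptyset$. In particular, distinct smooth fibers are not Hamiltonian isotopic.
\end{lem}
\begin{proof}
Chekanov's theorem \cite{Ch2} states that, for any compatible almost complex structure, the displacement energy of a closed Lagrangian is at least the least area of a non-constant holomorphic sphere, or disk with boundary on the Lagrangian. Here $c_1(X)$ and the Maslov class of $F_z$ vanish. So simple spheres and simple disks have expected dimensions $-2$ and $-1$, and for a generic structure there are none. A non-constant sphere covers a simple one, and the existence of a non-constant disk implies that of a simple one \cite{La}. Thus the displacement energy is infinite.
\end{proof}

\begin{lem}\label{lem: graph}
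A Lagrangian $L$ which is sufficiently $C^1$ close to a smooth fiber is Hamiltonian isotopic to a nearby fiber. This fiber varies smoothly when $L$ varies in a smooth family.
\end{lem}
\begin{proof}
In action-angle coordinates the fibers are the graphs of the constant $1$-forms on $T^2$, and $L$ is the graph of a closed form. The linear path from this form to its average has zero flux.
\end{proof}

Fix a small disk $B\subset\mathbb{P}^1$ around a critical value. Let $\delta,\gamma$ be a basis for the first homology of a nearby fiber, with $\delta$ the vanishing cycle. Integrating the $I$-holomorphic form $\omega-i\,\Im\Omega$ over $\delta$ and $\gamma$ gives holomorphic $1$-forms on the punctured disk, the second being multivalued. The first extends across the center without a zero. Shrinking $B$, we may write it as $dz$ for a coordinate $z$ in which $F_0$ is the nodal fiber. The second is $\varpi\,dz$, where $\varpi$ is the period of $F_z$. For a suitable orientation of $\gamma$, the local form of the period at an $I_1$ fiber \cite[Chapter V]{BHPV} gives
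\begin{equation}\label{eq: period}
0<\Im\varpi=-\frac{1}{2\pi}\log|z|+h(z),
\end{equation}
with $h$ harmonic on $B$. The flux of a path of fibers $F_{z(s)}$ has periods $\Re z'$ and $\Re(\varpi z')$ on $\delta$ and $\gamma$. For a vertical path $z=a+iv(s)$ these are
\begin{equation}\label{eq: flux}
0\quad\text{and}\quad -v'\,\Im\varpi .
\end{equation}

\subsection{Perturbation}

The set $\pi^{-1}(B)$ retracts onto $F_0$, so it carries a closed $1$-form $\alpha$ with periods $0$ on $\delta$ and $1$ on $\gamma$. Let $Y$ be a vector field on $X$ with $\iota_Y\omega=\alpha$ near $F_0$, and let $\psi_s$ be its flow. For small $s$, the map $\psi_s$ is symplectic on a fixed neighborhood of $F_0$. For small $y>0$ define
\begin{equation}\label{eq: Ly}
s(y)=\int_{-y}^{y}\Im\varpi(iv)\,dv,\qquad L^y=\psi_{s(y)}(F_{iy}).
\end{equation}
This is an embedded Lagrangian torus, and $s(y)\rightarrow0$ as $y\rightarrow0$. Since $|\psi_s^*\Omega-\Omega|\leq Cs$ and $F_{iy}$ is special Lagrangian, $L^y$ is graded with
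\begin{equation}\label{eq: angle}
|\theta|\leq Cs(y).
\end{equation}

\begin{prop}\label{prop: noSL}
For all sufficiently small $y>0$ the following hold.
\begin{enumerate}
\item Every Lagrangian $L\sim L^y$ intersects $F_{-iy}$.
\item $L^y$ is not Hamiltonian isotopic to a special Lagrangian.
\end{enumerate}
\end{prop}
\begin{proof}
Fix $y$ and put $s=s(y)$. For real $a$ near $0$, let $L^{y,a}=\psi_s(F_{a+iy})$ and define $b(a)$ by
\begin{equation}\label{eq: b}
\int_{b(a)}^{y}\Im\varpi(a+iv)\,dv=s .
\end{equation}
By~\eqref{eq: period}, $b$ is continuous and $b(0)=-y$. We claim that
\begin{equation}\label{eq: slide}
L^{y,a}\sim F_{a+ib(a)}\qquad\text{for }a\neq0 .
\end{equation}
Indeed, for $0\leq q\leq s$ define $v(q)$ by $\int_{v(q)}^y\Im\varpi(a+iv)\,dv=q$. Since $a\neq0$, the fibers $F_{a+iv(q)}$ are smooth, and by~\eqref{eq: flux} their flux has periods $(0,1)$. These are also the periods of $\alpha$. Hence $q\mapsto\psi_{s-q}(F_{a+iv(q)})$ has zero flux, which proves~\eqref{eq: slide}.

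Let $f$ be a Hamiltonian diffeomorphism. By~\eqref{eq: slide} and Lemma~\ref{lem: floer}, $f(L^{y,a})$ meets $F_{a+ib(a)}$ for $a\neq0$. Letting $a\rightarrow0$ gives (1).

Suppose now that $f(L^y)$ is special Lagrangian. It is then a smooth fiber, and by (1) it is $F_{-iy}$. Lemma~\ref{lem: graph} gives a smooth path $z(a)$ with $f(L^{y,a})\sim F_{z(a)}$. By~\eqref{eq: slide} and Lemma~\ref{lem: floer}, $z(a)=a+ib(a)$ for $a\neq0$. So $b$ is smooth at $0$. On the other hand, for $b<0<y$,
\[
\int_b^y\log(a^2+v^2)\,dv=2\pi|a|+\Big[v\log(a^2+v^2)-2v-2a\arctan\frac{a}{v}\Big]_{v=b}^{v=y}.
\]
Thus~\eqref{eq: b} has the form $S(a,b(a))-\frac12|a|=s$, with $S$ smooth near $(0,-y)$. It follows that $|a|$ is smooth at $0$, a contradiction.
\end{proof}

\section{The Gauss map along the mean curvature flow}\label{sec: gauss}

In this section $X$ is any compact Calabi-Yau surface, and Lagrangians may be immersed. Fix a small radius $R<1$, below the injectivity radius. Fix a non-increasing cutoff $\chi(r)$, equal to $1$ for $r\leq R/2$ and supported in $r<R$. Given $p\in X$, we identify $B(p,R)$ with a ball in $T_pX$ by normal coordinates. We write $x$ for the position vector field and $r=|x|$, and put
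\[
\rho=\frac{\chi(r)}{4\pi\tau}e^{-r^2/4\tau}.
\]

The orthogonal complex structures $P$ on $T_pX$ which commute with $I,J,K$ form a $2$-sphere. We regard the forms $\eta=\langle P\cdot,\cdot\rangle$ as the unit sphere of $\Lambda^-_p$, and extend them to $B(p,R)$ with constant coefficients. An oriented plane $\Pi\subset T_pX$ determines a unit vector $\nu(\Pi)\in\Lambda^-_p$ by $\eta|_\Pi=\langle\nu(\Pi),\eta\rangle\,dA$. For fixed $\theta$, an $I_\theta$-complex line is determined by $\nu$. For a closed oriented surface or integral cycle $M$, define $\Theta\in\mathbb{R}$ and $V\in\Lambda_p^-$ by
\[
\Theta(M;p,\tau)=\int_M\rho\,dA,\qquad\langle V(M;p,\tau),\eta\rangle=\int_M\rho\,\eta .
\]

Consider a smooth flow $L_t$ of closed graded Lagrangians for $t_1\leq t<t_0$, where $\tau_1:=t_0-t_1\leq(R/40)^2$. We take $\tau=t_0-t$, and abbreviate $\Theta(t)=\Theta(L_t;p,\tau)$ and $V(t)=V(L_t;p,\tau)$. Our goal is

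\begin{prop}\label{prop: conserve}
Suppose that $\Area(L_{t_1})\leq\Lambda$, $\Theta(t_1)\leq\Lambda$ and $|\theta|\leq\epsilon$. Then $\Theta(t)$ and $V(t)$ have limits $\Theta(t_0)$ and $V(t_0)$ as $t\rightarrow t_0$. Moreover, $\Theta(t_0)\leq\Theta(t_1)+C\sqrt{\tau_1}$ and
\[
|V(t_0)-V(t_1)|\leq C\left(|\Theta(t_1)-\Theta(t_0)|+\epsilon^2+\sqrt{\tau_1}\right),
\]
where $C$ depends only on $X$ and $\Lambda$.
\end{prop}

The derivative of $V$ is linear in the velocity of the rescaled flow, while the monotonicity formula controls only the square of this velocity. We will rewrite the linear term as the integral of a $1$-form over loops in the Lagrangian Grassmannian, and such an integral is quadratic in the length of the loops. For fixed $\theta$ our map to the Grassmannian is the Hopf projection, whose use in the study of tangent cones to calibrated cycles is well known; compare \cite{PR}.

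\subsection{The flat model}

Fix $P$ and $\eta$. On $(T_pX\setminus0)\times\mathbb{R}/2\pi\mathbb{Z}$, with coordinates $(x,\theta)$, write $(J_1,J_2,J_3)=(J,I_\theta,K_\theta)$. Using the constant structure of $T_pX$, define
\[
e_k=r^{-2}\langle J_kx,dx\rangle,\qquad m_k=r^{-2}\langle Px,J_kx\rangle,\qquad\lambda=\langle Px,dx\rangle .
\]
Then $d\lambda=2\eta$. Since $Px\perp x$, we also have $\lambda=r^2\sum_km_ke_k$. Set
\[
e=e_1-\tfrac12d\theta,\qquad\sigma=m_1e+m_3e_3 .
\]
Let $G$ be the Grassmannian of oriented Lagrangian planes in $T_pX$, and let $\Pi(x,\theta)\in G$ be the plane spanned by $x$ and $I_\theta x$.

\begin{lem}\label{lem: sigma}
We have $d\sigma=4m_2\,e\wedge e_3$, and $\sigma$ is the pull-back under $\Pi$ of a smooth $1$-form on $G$. For any finite union of loops $\Gamma$,
\begin{equation}\label{eq: loop}
\Big|\int_\Gamma\sigma\Big|\leq C\Big(\int_\Gamma|e_1|+|e_3|+|d\theta|\Big)^2 .
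\end{equation}
\end{lem}
\begin{proof}
The bilinear forms $B_k(v,w)=\langle Pv,J_kw\rangle$ are symmetric, because $P$ commutes with $J_k$. We have $J_1J_2=J_3$ and $\del_\theta J_3=-J_2$. Evaluating on the frame $x,J_1x,J_2x,J_3x,\del_\theta$ gives
\[
\begin{aligned}
de&=2e_2\wedge e_3, &\qquad dm_1&=2m_3e_2-2m_2e_3,\\
de_3&=2e\wedge e_2, & dm_3&=2m_2e-2m_1e_2 .
\end{aligned}
\]
In $d\sigma$ the terms containing $e_2$ cancel, leaving $4m_2\,e\wedge e_3$.

The map $\Pi$ is a fiber bundle whose fibers are punctured planes. Its vertical space is spanned by $x$ and $J_2x$, and is the common kernel of $e_1,e_3,d\theta$. Both $\sigma$ and $d\sigma$ annihilate this space and the fibers are connected, so $\sigma$ descends to $G$. By scale invariance and compactness,
\begin{equation}\label{eq: dPi}
|d\Pi|\leq C(|e_1|+|e_3|+|d\theta|)
\end{equation}
on each tangent vector. Finally, the integral of a fixed $1$-form on $G$ over a loop of length $\ell$ is at most $C\ell^2$. For short loops this follows by coning off and Stokes' theorem, and for the others it follows from the bound $C\ell$.
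\end{proof}

We pull these forms back to a graded Lagrangian $L\cap B(p,R)$, using its position and its Lagrangian angle. Let $x^T$ and $x^\perp$ be the tangential and normal parts of $x$ with respect to $g$.

\begin{lem}\label{lem: point}
On $L\cap B(p,R)$ we have
\begin{align}
|e_1|+|e_3|&\leq C(r^{-2}|x^\perp|+r),\label{eq: p1}\\
r\,dr\wedge\iota_{x^\perp}\eta&=-r^3dr\wedge(m_1e_1+m_3e_3)+O(|x^\perp|^2+r^4),\label{eq: p2}\\
r\,dr\wedge\iota_{H}\eta&=-\tfrac12\,d\theta\wedge d(r^2m_1)+O\big((|x^\perp|+r^3)|H|\big).\label{eq: p3}
\end{align}
\end{lem}
\begin{proof}
Suppose first that $X$ is flat. The tangent plane is $J_2$-complex, while $J_1$ and $J_3$ exchange it with the normal plane. This gives $|e_1|=|e_3|=r^{-2}|x^\perp|$. For a function $f$ and a $1$-form $\beta$ on $L$ we have $df\wedge\beta=\beta(J_2\nabla f)\,dA$. Omitting $dA$, we get $r\,dr\wedge\iota_w\eta=B_2(w,x^T)$ for any vector $w$. Now
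\[
\begin{aligned}
r^3dr\wedge(m_1e_1+m_3e_3)&=r\,dr\wedge(\lambda-r^2m_2e_2)=B_2(x,x^T)-m_2|x^T|^2\\
&=-B_2(x,x^\perp)+m_2|x^\perp|^2=-B_2(x^\perp,x^T)+O(|x^\perp|^2),
\end{aligned}
\]
which is~\eqref{eq: p2}. Since $r^2m_1=B_1(x,x)$ and $H=J_1\nabla\theta$,
\[
B_2(H,x^T)=-B_1(x^T,J_2\nabla\theta)=-\tfrac12\,d\theta\wedge d(r^2m_1)+O(|x^\perp||H|),
\]
which is~\eqref{eq: p3}.

In general, radial parallel transport to $p$ preserves $g,I,J,K$ and $x$, and it differs from the coordinate identification by $O(r^2)$. We apply the linear algebra above to the transported plane and vectors. Undoing the transport produces the additional errors $r$, $r^4$ and $r^3|H|$.
\end{proof}

\subsection{The conservation law}

Put $\Phi=H+x^\perp/2\tau$ and
\[
\cD(t)=\int_{L_t}\rho\Big(|H|^2+\frac{|x^\perp|^2}{\tau^2}\Big),\qquad\cE(t)=\tau^{-1/2}+\int_{L_t}|H| .
\]
The area decreases at the rate $\int|H|^2$, so the Cauchy-Schwarz inequality gives $\int_{t_1}^{t_0}\cE\,dt\leq C\sqrt{\tau_1}$. Two kinds of error will occur. Terms containing a derivative of $\chi$ are supported in $r\geq R/2$. There the Gaussian absorbs any power of $\tau$, so these terms are $O(1+|H|)$. Terms coming from the curvature of $X$ are handled by
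\begin{equation}\label{eq: err}
\Big(1+\frac{r^4}{\tau^2}\Big)\rho\leq C\tau^{-1/2}\rho+C,
\end{equation}
which one checks separately for $r^2/\tau\leq\tau^{-1/4}$ and $r^2/\tau\geq\tau^{-1/4}$.

\begin{lem}\label{lem: mono}
Under the assumptions of Proposition~\ref{prop: conserve}, $\Theta(t)\leq\Theta(t_1)+C\sqrt{\tau_1}$, the limit $\Theta(t_0)$ exists, and
\[
\int_{t_1}^{t_0}\cD\,dt\leq C\left(|\Theta(t_1)-\Theta(t_0)|+\epsilon^2+\sqrt{\tau_1}\right).
\]
\end{lem}
\begin{proof}
We have $\nabla^2(r^2/2)=g+O(r^2)$ on $X$. So Huisken's computation \cite{Hu} and~\eqref{eq: err} give, for a function $f$ on the flow,
\[
\Big|\frac{d}{dt}\int f\rho-\int\rho\,(\del_t-\Delta)f+\int f\rho\,|\Phi|^2\Big|\leq C\sup|f|\,\big(\tau^{-1/2}\Theta+\cE\big).
\]
Take $f=1$. Gr\"onwall's inequality bounds $\Theta$, so the right side is at most $C\cE$. This proves the first two assertions, and shows that $\iint\rho|\Phi|^2=\Theta(t_1)-\Theta(t_0)+O(\sqrt{\tau_1})$. Next take $f=\theta^2$, as in \cite{N1}. Since $(\del_t-\Delta)\theta^2=-2|H|^2$, we get $\iint\rho|H|^2\leq C\epsilon^2$. It remains to note that $x^\perp/\tau=2(\Phi-H)$.
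\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: conserve}]
By Lemma~\ref{lem: mono} it suffices to show that $|V'|\leq C(\cD+\cE)$. Fix a unit $\eta$, and write $\approx$ for equality up to $O(\cD+\cE)$.

{\em Step 1.} Up to a derivative of $\chi$, we have $\del_t(\rho\eta)=\frac{1}{2\tau}\mathcal{L}_x(\rho\eta)$. The contraction of a $3$-form with $x^T$ restricts to zero on $L_t$. Hence Cartan's formula gives
\[
\langle V',\eta\rangle\approx\int_{L_t}\iota_\Phi(d\rho\wedge\eta)=\int_{L_t}d\rho(\Phi)\,\eta-d\rho\wedge\iota_\Phi\eta\approx\frac{1}{2\tau}\int_{L_t}\rho\,r\,dr\wedge\iota_\Phi\eta .
\]
In the last step we used $r\,dr(\Phi)=\langle x^\perp,\Phi\rangle$. Stokes' theorem for $\rho\,r^2m_1\,d\theta$ gives
\[
\frac1\tau\int_{L_t}\rho\,d\theta\wedge d(r^2m_1)\approx-\frac{1}{2\tau^2}\int_{L_t}\rho\,m_1r^3dr\wedge d\theta .
\]
Combining these with~\eqref{eq: p2}, \eqref{eq: p3} and~\eqref{eq: err}, we obtain
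\begin{equation}\label{eq: Vprime}
\langle V',\eta\rangle\approx-\frac14\int_{L_t}w\,dr\wedge\sigma,\qquad w(r)=\tau^{-2}r^3\rho .
\end{equation}

{\em Step 2.} Put $f=|e_1|+|e_3|+|H|$ on $L_t$, and let $A_0=L_t\cap\{\sqrt\tau\leq r\leq2\sqrt\tau\}$. On $A_0$ the function $\rho$ is comparable to $\tau^{-1}$. So $\Area(A_0)\leq C\tau$, and~\eqref{eq: p1} gives $\tau^{-1}\int_{A_0}f^2\leq C(\cD+\cE)$. By the coarea formula there is a regular value $r_*\in[\sqrt\tau,2\sqrt\tau]$ such that $\Gamma=L_t\cap\{r=r_*\}$ satisfies
\[
{\rm Length}(\Gamma)\leq C\sqrt\tau,\qquad\int_\Gamma f^2\leq\frac{C}{\sqrt\tau}\int_{A_0}f^2 .
\]
Then~\eqref{eq: loop} and the Cauchy-Schwarz inequality yield
\begin{equation}\label{eq: slice}
\frac1\tau\Big|\int_\Gamma\sigma\Big|\leq C(\cD+\cE).
\end{equation}

{\em Step 3.} Define $k(r)=\int_0^rw$ for $r<r_*$, and $k(r)=-\int_r^\infty w$ for $r>r_*$. The jump of $k$ at $r_*$ has size $\int_0^\infty w\leq C\tau^{-1}$, and direct integration gives
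\begin{equation}\label{eq: k}
|k|\leq C\tau^{-2}\rho\,r^2\min\{r^2,\tau\}.
\end{equation}
The form $k\sigma$ extends smoothly over $r=0$, since $r^{-4}k$ and $r^4\sigma$ do. Applying Stokes' theorem on the two sides of $\Gamma$,
\[
\int_{L_t}w\,dr\wedge\sigma=\Big(\int_0^\infty w\Big)\int_\Gamma\sigma-\int_{L_t}k\,d\sigma .
\]
The first term is controlled by~\eqref{eq: slice}. By Lemma~\ref{lem: sigma}, $|d\sigma|\leq4(|e_1|+|H|)|e_3|$. So~\eqref{eq: p1} and~\eqref{eq: k} give
\[
|k\,d\sigma|\leq C\rho\Big(\frac{|x^\perp|^2}{\tau^2}+\frac{|H||x^\perp|}{\tau}+\frac{r^4}{\tau}+\frac{r^3|H|}{\tau}\Big).
\]
By~\eqref{eq: err} the integral of this is $O(\cD+\cE)$, which completes the proof.
\end{proof}

\section{Finite time singularities}\label{sec: flow}

In this section we return to the setting of Section~\ref{sec: tori}. We show that the flow of $L^y$ stays embedded while it is smooth, and that it cannot be smooth and embedded forever. We begin with two compactness statements.

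\begin{lem}\label{lem: cpct}
Let $M_j$ be closed Lagrangians in the class $[F]$ with $\cos\theta\geq\frac12$ and $\Area(M_j)\rightarrow Z_0$. Suppose that $M_j$ meets $F_{z_j}$, and that $z_j\rightarrow z$. Then $M_j\rightarrow F_z$ as currents, and the area measures converge.
\end{lem}
\begin{proof}
A subsequence converges to an integral cycle in the class $[F]$ of mass at most $Z_0$. This cycle is calibrated by $\Re\Omega$. By King's theorem \cite{Ki} it is an effective divisor on $(X,I)$, hence a fiber. No mass is lost, so the area measures converge.

To identify the fiber, take $q_j\in M_j\cap F_{z_j}$ and let $a(r)=\Area(M_j\cap B(q_j,r))$. Cone off the boundary loops in a coordinate ball. For almost every small $r$, Stokes' theorem and the coarea formula give
\[
a(r)\leq2\int_{M_j\cap B(q_j,r)}\Re\Omega\leq C\,{\rm Length}(M_j\cap\del B(q_j,r))^2\leq Ca'(r)^2 .
\]
Thus $a(r)\geq cr^2$, as in \cite{N1}. Every limit point of $q_j$ therefore lies on the limit fiber, which must be $F_z$.
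\end{proof}

\begin{lem}\label{lem: blowup}
Let $f_j$ be diffeomorphisms of $X$ converging to the identity in $C^1$. Let $z_j\rightarrow0$, $\tau_j\rightarrow0$ and $p_j\in X$, and put $M_j=f_j(F_{z_j})$. Then
\begin{equation}\label{eq: start}
\limsup\Theta(M_j;p_j,\tau_j)\leq2,\qquad\limsup|V(M_j;p_j,\tau_j)|<2 .
\end{equation}
\end{lem}
\begin{proof}
Pass to a subsequence realizing the upper limit in question, along which $p_j\rightarrow p$. Rescale by $\tau_j^{-1/2}$ about $f_j^{-1}(p_j)$ in the source of $f_j$, and about $p_j$ in the target. The rescaled maps converge in $C^1_{loc}$ to the identity of $T_pX$. The fibers are minimal and have equal areas, so their area ratios are uniformly bounded and the Gaussian tails are uniformly small. It therefore suffices to consider a limit $\mathcal{C}$ of the rescaled fibers.

If $p$ is not the node of $F_0$, then $\mathcal{C}$ is empty or a line. At the node, choose holomorphic coordinates with $z\circ\pi=w_1w_2$. The rescaled fibers are the zero divisors of polynomials
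\[
c_0w_1w_2+c_1w_1+c_2w_2+c_3,\qquad\sum|c_k|^2=1 .
\]
After passing to a subsequence, they converge as currents to the zero divisor $\mathcal{C}$ of another such polynomial. Being calibrated, they also converge as measures.

In all cases $|V(\mathcal{C})|\leq\Theta(\mathcal{C})\leq\deg\mathcal{C}\leq2$. If $|V(\mathcal{C})|=2$, then $\mathcal{C}$ is a conic on which $\nu$ is constant. It then consists of two parallel or equal lines. This is impossible, since $w_1w_2$ is not a square.
\end{proof}

\begin{prop}\label{prop: embedded}
There is $\epsilon_1>0$ with the following property. Let $0<y<\epsilon_1$, and let $f$ be a diffeomorphism within $\epsilon_1$ of the identity in $C^1$. Suppose that $L=f(F_{iy})$ is Lagrangian and $L\sim L^y$. Then the mean curvature flow of $L$ is embedded for as long as it is smooth.
\end{prop}
\begin{proof}
If not, there are such flows $L_{j,t}$, with $y_j\rightarrow0$ and $f_j\rightarrow{\rm id}$, which have a first multiple point $p_j$ at a smooth time $t_j>0$. By the maximum principle $|\theta|\leq\epsilon_j$ along the $j$-th flow, where $\epsilon_j\rightarrow0$. In particular the areas lie between $Z_0$ and $Z_0/\cos\epsilon_j$.

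We claim that, along a subsequence, there are $0<\tau_j\leq t_j$ with $\tau_j\rightarrow0$ such that $M_j=L_{j,t_j-\tau_j}$ satisfies~\eqref{eq: start}. If $t_j\rightarrow0$, take $\tau_j=t_j$ and apply Lemma~\ref{lem: blowup}. Otherwise we may assume that $t_j\geq c>0$ and $p_j\rightarrow p$. Fix $\tau<c$. The flow is embedded before time $t_j$, so $L_{j,t_j-\tau}\sim L^{y_j}$. By Proposition~\ref{prop: noSL} this torus meets $F_{-iy_j}$, and by Lemma~\ref{lem: cpct} it converges to $F_0$. Hence its values of $\Theta$ and $V$ at $(p_j,\tau)$ converge to those of $F_0$ at $(p,\tau)$. The claim follows from Lemma~\ref{lem: blowup}, applied to $F_0$, and a diagonal argument.

Now apply Proposition~\ref{prop: conserve} on $[t_j-\tau_j,t_j)$, with center $p_j$. The flow is smooth at time $t_j$. So the final value of $\Theta$ is the number of sheets through $p_j$, and the final value of $V$ is the sum of the vectors $\nu$ of their tangent planes. By~\eqref{eq: start} there are exactly two sheets for large $j$, and the change in $\Theta$ tends to zero. The change in $V$ therefore tends to zero as well. Thus the two tangent planes $\Pi_j,\Pi_j'$ satisfy
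\begin{equation}\label{eq: transverse}
\limsup|\nu(\Pi_j)+\nu(\Pi_j')|<2 .
\end{equation}

A transverse double point would persist to earlier times, so $\Pi_j$ and $\Pi'_j$ share a unit vector $v$. They then have oriented orthonormal bases $(v,I_\theta v)$ and $(v,I_{\theta'}v)$, with $|\theta|,|\theta'|\leq\epsilon_j$. Hence $|\nu(\Pi_j)-\nu(\Pi_j')|\leq2\epsilon_j$, contradicting~\eqref{eq: transverse}.
\end{proof}

\begin{prop}\label{prop: longtime}
There is $\epsilon_2>0$ such that, if $y$ is small, $L\sim L^y$ and $|\theta|<\epsilon_2$ on $L$, then the mean curvature flow of $L$ cannot be smooth and embedded for all $t\geq0$.
\end{prop}
\begin{proof}
Integral $2$-cycles of mass at most $2Z_0+1$ lie in finitely many homology classes. Choose $\epsilon_2<\pi/3$ so that each of these classes has either $\Im Z=0$ or $|\Im Z|>3Z_0\epsilon_2$. Suppose that the flow $L_t$ is smooth and embedded for all time.

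We first show that $\Area(L_t)\rightarrow Z_0$. Since $\iint|\nabla\theta|^2<\infty$, there are times $t_j\rightarrow\infty$ with $\int_{L_{t_j}}|\nabla\theta|\rightarrow0$. By the coarea formula there are regular values $c_j>0$, with $c_j\rightarrow0$, such that the length of $\{\theta=c_j\}\subset L_{t_j}$ tends to zero. Cap off $\{\theta\geq c_j\}$ by disks whose total area tends to zero. The resulting cycle has mass at most $2Z_0+1$, and
\[
\Im Z=\int_{\{\theta\geq c_j\}}\sin\theta+o(1).
\]
The integral lies in $[0,2Z_0\epsilon_2]$, so by our choice of $\epsilon_2$ it tends to zero. Since $\int_{L_t}\sin\theta=\Im Z_0=0$, we conclude that $\int_{L_{t_j}}|\sin\theta|\rightarrow0$. Now $\Area(L_t)-Z_0=\int_{L_t}(1-\cos\theta)$ is non-increasing, so it tends to zero.

Each $L_t$ is Hamiltonian isotopic to $L^y$, and hence meets $F_{-iy}$. By Lemma~\ref{lem: cpct}, the area measure of $L_t$ converges to that of the smooth fiber $F_{-iy}$. By Lemma~\ref{lem: mono}, all Gaussian density ratios at small scales and large times are then below any given constant greater than $1$. White's local regularity theorem \cite{W} bounds the curvature and its derivatives, so $L_t\rightarrow F_{-iy}$ smoothly with multiplicity one. By Lemma~\ref{lem: graph}, $L_t$ is Hamiltonian isotopic to a smooth fiber for large $t$. This contradicts Proposition~\ref{prop: noSL}.
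\end{proof}

\section{Applications to the Thomas-Yau conjecture}\label{sec: TY}

In this section we verify the stability hypotheses. They turn out to hold for homological reasons.

\begin{lem}\label{lem: gap}
Let $X$ be as in Theorem~\ref{thm: main}. There is $\kappa>0$ with the following property. If $[F]=v_1+v_2$, where $v_k\in H_2(X,\mathbb{Z})$ are non-zero, $\omega(v_k)=0$ and $v_k^2\geq-2$, then
\[
|Z(v_1)|+|Z(v_2)|\geq Z_0+\kappa .
\]
\end{lem}
\begin{proof}
The intersection form is negative definite on the orthogonal complement of $\omega,\Re\Omega,\Im\Omega$. Hence only finitely many classes satisfy $\omega(v)=0$, $v^2\geq-2$ and $|Z(v)|\leq2Z_0$. So we need only exclude equality in the triangle inequality.

In that case $Z(v_1)$ and $Z(v_2)$ are real and non-negative, so the $v_k$ have type $(1,1)$ for $I$. By the Riemann-Roch theorem one of $\pm v_k$ is effective. It is $v_k$, because $\Re\Omega$ is a K\"ahler form for $I$. The sum of the two effective divisors is a fiber, which is impossible since all fibers are reduced and irreducible.
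\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
We may assume that $\epsilon<\epsilon_2$ and $Z_0/\cos\epsilon<Z_0+\kappa$. Take $L=L^y$. By~\eqref{eq: angle}, $|\theta|<\epsilon$ when $y$ is small.

A closed, connected, oriented, embedded Lagrangian surface of genus $\mathfrak{g}$ has self-intersection $2\mathfrak{g}-2\geq-2$. So Lemma~\ref{lem: gap} applies to every decomposition of $L$, and gives
\[
\Area(L)\leq\frac{Z_0}{\cos\epsilon}<|Z(L_1)|+|Z(L_2)| .
\]
This is the second condition in~\eqref{eq: TY}. If both phases were in $(-\epsilon,\epsilon)$, taking real parts would give $Z_0\geq(|Z(L_1)|+|Z(L_2)|)\cos\epsilon$, contrary to the same inequality. This proves (1).

Part (2) is Proposition~\ref{prop: noSL}. Part (3) follows from Propositions~\ref{prop: embedded} and~\ref{prop: longtime}, with $f=\psi_{s(y)}$ and $y$ small. A torus sufficiently $C^1$ close to $L$ is the image of $L$ under a diffeomorphism $C^1$ close to the identity. So the same two propositions give the last assertion.
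\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: main}]
Start with an elliptic $K3$ surface with a section and $24$ fibers of type $I_1$. The class $[F]$ is primitive. Since $h^1(\mathcal{O}(F_z))=0$, the fibration persists under the small deformations for which $[F]$ stays of type $(1,1)$, and its singular fibers remain of type $I_1$. By the local Torelli theorem \cite[Chapter VIII]{BHPV}, the real parts of the holomorphic $2$-forms on these deformations fill an open subset of $[F]^\perp\subset H^2(X,\mathbb{R})$. Yau's theorem \cite{Y} and hyper-K\"ahler rotation now give surfaces as in Theorem~\ref{thm: main}, with $[\omega]$ any point of this open set. Choosing a rational point and rescaling proves (1), by Kodaira's embedding theorem.

Next choose $[\omega]$ outside countably many hyperplanes, so that an integral class $v$ has $\omega(v)\in\mathbb{Q}$ only if $v\in\mathbb{Z}[F]$. Every integral Lagrangian cycle then has class in $\mathbb{Z}[F]$. So $[F]$ is not a sum of two such classes with $\Re Z>0$.

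Moreover, a closed, connected, embedded, graded Lagrangian now has self-intersection zero, and hence is a torus. Entov-Verbitsky \cite{EV} proved that a Lagrangian torus of Maslov class zero in a K\"ahler $K3$ surface has a non-zero, primitive homology class. Its class is therefore $\pm[F]$. Two such classes cannot add up to $[F]$. So the torus $L$ of Theorem~\ref{thm: main} has no decomposition, and in particular it is stable. This proves (2).

For (3), let $m=n-2$ and $E=\mathbb{C}^m/\mathbb{Z}[i]^m$, with its standard forms $\omega_E,\Omega_E$. Take the product of this $L$ with $\mathbb{R}^m/\mathbb{Z}^m$ in $X\times E$. Its flow is a product, so it becomes singular in finite time. Let $\mathcal{C}$ be an integral Lagrangian cycle in $X\times E$. For $\beta\in H^m(E,\mathbb{Z})$, let $v_\beta\in H_2(X,\mathbb{Z})$ be the slant product of $[\mathcal{C}]$ with $\beta$. The vanishing of $\int_{\mathcal{C}}(\omega+\omega_E)\wedge\beta$ shows that $\omega(v_\beta)\in\mathbb{Z}$, and so $v_\beta\in\mathbb{Z}[F]$. Hence $\Re\int_{\mathcal{C}}\Omega\wedge\Omega_E\in Z_0\mathbb{Z}$. Our torus attains the least positive value $Z_0$, which gives the required property.
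\end{proof}

\section{Uniqueness of tangent flows}\label{sec: unique}

In this section we prove Theorem~\ref{thm: unique} by localizing the conservation law near each plane of the cone. We keep the notation of Section~\ref{sec: gauss}, and allow constants to depend on the flow. The monotonicity formula bounds the area ratios of $L_t$ uniformly. By Lemma~\ref{lem: mono}, $\cD+\cE$ is integrable up to $t_0$.

Let $\tilde L_t=\tau^{-1/2}L_t$ in normal coordinates at $p$. We use the following theorem of Neves \cite[Theorem A]{N1}; see \cite{LSS} for the setting of a Calabi-Yau surface. Every sequence $t_j\rightarrow t_0$ has a subsequence along which
\begin{equation}\label{eq: neves}
\int_{\tilde L_{t_j}}f(x,\theta)\longrightarrow\sum_kn_k\int_{\Pi_k}f(x,\theta_k)
\end{equation}
for all continuous $f$ of compact support. Here the $\Pi_k$ are finitely many Lagrangian planes through the origin, with angles $\theta_k$ and multiplicities $n_k\in\mathbb{N}$. The set $\{\theta_k\}$ does not depend on the sequence. The tangent flows are the static flows given by these limits.

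Under the hypothesis of Theorem~\ref{thm: unique} there is a single angle $\bar\theta$. Every limit is then a sum of $\Theta(t_0)$ complex lines for $I_{\bar\theta}$, counted with multiplicity. The convergence also holds as currents. Indeed, by the constancy theorem a limit current is a combination of the $\Pi_k$, and its coefficients are found by taking $f=f_0(x)\cos(\theta-\bar\theta)$ in~\eqref{eq: neves}.

Fix one limit $\mathcal{C}=\sum n_k\Pi_k$, with the $\Pi_k$ distinct, and hence pairwise transverse. Choose a smooth function $\xi:T_pX\setminus0\rightarrow[0,1]$, homogeneous of degree $0$, equal to $1$ near $\Pi_1\setminus0$ and to $0$ near the other punctured planes. There are a neighborhood $\mathcal{U}\subset G$ of $\{\Pi_k\}$ and a smooth function $\hat\xi:G\rightarrow[0,1]$ such that $\xi\equiv\hat\xi(\Pi)$ near $\Pi\setminus0$ for each $\Pi\in\mathcal{U}$. Choose a smooth function $u:G\rightarrow[0,1]$ which vanishes near every $\Pi_k$ and equals $1$ outside $\mathcal{U}$.

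We pull $\hat\xi$ and $u$ back to $L_t$ by $\Pi(x,\theta)$, and put $f=|e_1|+|e_3|+|H|$ as before. Since $x\in\Pi(x,\theta)$, and by~\eqref{eq: dPi},
\begin{equation}\label{eq: u}
|\xi-\hat\xi|\leq u,\qquad|d\xi|\leq Cu/r,\qquad|\nabla u|\leq Cf .
\end{equation}
Define
\[
\langle V_\xi(t),\eta\rangle=-\frac12\int_{L_t}d\rho\wedge\xi\lambda,\qquad Q(t)=\tau^{-2}\int_{L_t}\rho\,r^2u^2 .
\]
For $\xi\equiv1$ the first formula gives $V$, by Stokes' theorem.

\begin{lem}\label{lem: local}
We have $|V_\xi'|\leq C(\cD+\cE+Q)$.
\end{lem}
\begin{proof}
The form $-\frac12d\rho\wedge\xi\lambda$ is $C^1$ across $r=0$ and has the same scaling as $\rho\eta$. Its exterior derivative is $d\rho\wedge(\xi\eta+\frac12d\xi\wedge\lambda)$. We repeat the proof of Proposition~\ref{prop: conserve}, applying Stokes' theorem to $\xi\rho\,r^2m_1d\theta$ and $\xi k\sigma$, which are also $C^1$ across $r=0$. The new interior terms are the integrals of constant multiples of
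\[
\iota_\Phi(d\rho\wedge d\xi\wedge\lambda),\qquad\tau^{-1}\rho\,r^2m_1\,d\xi\wedge d\theta,\qquad k\,d\xi\wedge\sigma .
\]
By~\eqref{eq: u}, \eqref{eq: p1} and~\eqref{eq: k}, each is bounded by
\begin{equation}\label{eq: extra}
C\int_{L_t}\rho\,\frac{ru}{\tau}\Big(|H|+\frac{|x^\perp|}{\tau}+r\Big)+C\cE\leq C(\cD+\cE+Q).
\end{equation}

The boundary term is now at most $C\tau^{-1}|\int_\Gamma\xi\sigma|$. The form $\hat\xi\sigma$ descends to $G$, so it satisfies~\eqref{eq: loop} and hence~\eqref{eq: slice}. We may choose $r_*$ so that also $\int_\Gamma uf\leq C\tau^{-1/2}\int_{A_0}uf$. The contribution of $(\xi-\hat\xi)\sigma$ is then bounded by~\eqref{eq: extra} as well.
\end{proof}

Let $A_1=L_t\cap\{\sqrt\tau\leq r\leq10\sqrt\tau\}$ and $A_2=L_t\cap\{\frac12\sqrt\tau\leq r\leq20\sqrt\tau\}$.

\begin{lem}\label{lem: poincare}
There is $\delta_0>0$ such that $Q\leq C(\cD+\cE)$ at every time for which $\Area(A_2\cap\{u>0\})\leq\delta_0\tau$.
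\end{lem}
\begin{proof}
The first variation formula for the vector field $hx$ reads
\begin{equation}\label{eq: first}
\int_{L_t}\big(2+O(r^2)\big)h+\langle\nabla h,x^T\rangle=-\int_{L_t}h\,\langle x^\perp,H\rangle ,
\end{equation}
where the term $O(r^2)$ has size at most $1$ since $R$ is small.

First take $h=\tau^{-3}\zeta^2r^2u^2$, where $\zeta(r)$ decreases from $1$ to $0$ on $[\sqrt\tau,2\sqrt\tau]$. Since $\langle\nabla r^2,x^T\rangle\geq0$, the Cauchy-Schwarz inequality and~\eqref{eq: u} give
\[
\tau^{-3}\int\zeta^2r^2u^2\leq C\tau^{-3}\int_{r\leq2\sqrt\tau}\big(r^4f^2+r^2|x^\perp||H|\big)+C\tau^{-2}\int_{A_1}u^2 .
\]
Next take $h=\tau^{-1}\zeta^2\rho u^2$, where now $\zeta$ increases from $0$ to $1$ on $[9\sqrt\tau,10\sqrt\tau]$. The derivative of the Gaussian contributes $-h(r^2-|x^\perp|^2)/2\tau$ to~\eqref{eq: first}. On the support of $\zeta$ we have $r^2/2\tau-3\geq r^2/4\tau$. Hence
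\[
\tau^{-2}\int\zeta^2\rho\,r^2u^2\leq C\int_{r\geq9\sqrt\tau}\rho f^2+C(\cD+\cE)+C\tau^{-2}\int_{A_1}u^2 .
\]
Adding the two estimates and using~\eqref{eq: p1}, we find
\[
Q\leq C(\cD+\cE)+C\tau^{-2}\int_{A_1}u^2 .
\]

Finally, apply the Michael-Simon inequality \cite{MS}, in the form $\|v\|_{L^2}\leq C\int(|\nabla v|+|H||v|+|v|)$, to $v=\zeta u$. Here $\zeta$ equals $1$ on $A_1$ and is supported in $A_2$. The integrand vanishes where $u=0$, so the Cauchy-Schwarz inequality gives
\[
\tau^{-2}\int_{A_1}u^2\leq\frac{C\delta_0}{\tau}\int_{A_2}\Big(\frac{u^2}{\tau}+f^2\Big)\leq C\delta_0(Q+\cD+\cE).
\]
For small $\delta_0$ the term $Q$ on the right is absorbed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: unique}]
The area measures of $\tilde L_t$ form a continuous, precompact path in the weak topology. Let $d$ be a metric for this topology. Choose $\delta>0$ so small that every limit $\mathcal{C}'$ with $d(\mathcal{C},\mathcal{C}')\leq\delta$ consists of $n_k$ planes near each $\Pi_k$, all lying in the interior of $\{u=0\}$.

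Suppose that $\mathcal{C}$ is not the only limit. After decreasing $\delta$, we find times $t_j<t_j'$ tending to $t_0$ such that
\[
\tilde L_{t_j}\rightarrow\mathcal{C},\qquad\tilde L_{t_j'}\rightarrow\mathcal{C}',\qquad d(\mathcal{C},\mathcal{C}')=\delta,
\]
and $d(\mathcal{C},\tilde L_t)\leq\delta$ on $[t_j,t_j']$. Apply~\eqref{eq: neves} to an arbitrary sequence of times in these intervals. It shows that $\tau^{-1}\Area(A_2\cap\{u>0\})\rightarrow0$ uniformly on them. So Lemmas~\ref{lem: local} and~\ref{lem: poincare} give, for large $j$,
\[
|V_\xi(t_j')-V_\xi(t_j)|\leq C\int_{t_j}^{t_0}(\cD+\cE)\,dt\longrightarrow0 .
\]
Let $\Pi'_1,\ldots,\Pi'_{n_1}$ be the planes of $\mathcal{C}'$ near $\Pi_1$. Passing to the limit, we obtain
\[
\nu(\Pi_1')+\cdots+\nu(\Pi'_{n_1})=n_1\,\nu(\Pi_1).
\]
All the vectors $\nu$ have unit length, so they are all equal. These planes have the same angle $\bar\theta$, so each $\Pi'_l$ equals $\Pi_1$. The same argument, on the same intervals, applies to every $\Pi_k$ if $\delta$ is small enough. Thus $\mathcal{C}'=\mathcal{C}$, a contradiction.
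\end{proof}

\end{document}
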